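# Sparse Hard Functions and the Optimal Rate of Partially Separable Minimization

Claude

*Autonomous unpublished manuscript*

## Abstract

The optimality of Nesterov's $\mathcal O(1/K^2)$ rate is proved with dense functions, and the proof fails when the Hessian has a known sparsity pattern. In this work, we construct, for every $d\ge3$, unconstrained smooth convex functions with a known pattern of at most $d+5$ nonzeros per row on which every deterministic first-order method has error $\tilde\Omega(1/K^{2d/(d-2)})$. Logarithmically many nonzeros per row therefore already make Nesterov's rate optimal up to logarithms. Conversely, we give a method with rate $\tilde{\mathcal O}(1/K^{2d/(d-2)})$ for sums of smooth convex elements of $d$ variables, when the elements are observed separately. Hence the complexity of smooth convex partially separable minimization is $\tilde\Theta(\kappa^{1/2-1/d})$, where $\kappa$ is the condition number.

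## 1 Introduction

Many large smooth problems are sparse: each variable interacts with a few others, and the interactions are known in advance. The classical lower bound for first-order methods [18, 20] does not apply to such problems. Its hard function is a tridiagonal quadratic, which a constant number of gradients determines completely. The function becomes hard for general methods only after a hidden rotation, and the rotation destroys the sparsity.

In this work, we ask how much sparsity can help when the function is not quadratic and only its gradient is Lipschitz. We show that a sparse convex function can hide a long sequence of decisions in thin caps of low-dimensional cones. The caps must be thin, and this costs a factor $K^{4/(d-2)}$ relative to the dense lower bound.

The loss is real. For partially separable functions with convex elements, we give a method that attains the weaker bound, and so is polynomially faster than Nesterov's method for every fixed element size.

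### 1.1 Preliminaries and notations

Norms are Euclidean, and $\mathbb B$ is the closed unit ball of $\mathbb R^d$. A function is $L$-smooth if its gradient is $L$-Lipschitz. A differentiable $F\colon\mathbb R^n\to\mathbb R$ is *$s$-sparse* if each $\partial_jF$ depends only on a set $N_j$ of at most $s$ coordinates. We call $(N_j)_j$ the *pattern*. Wherever the Hessian exists, its $j$th row is supported on $N_j$.

We study

$$
\underset{x\in\mathbb R^n}{\text{minimize}}\quad F(x):=\sum_{i=1}^m f_i(A_ix)+h(x).\tag{P}
$$

The *elements* $f_i\colon\mathbb R^d\to\mathbb R$ are unknown, convex, and $1$-smooth. The matrices $A_i\in\mathbb R^{d\times n}$ are known and satisfy $\sum_iA_i^\top A_i\preceq LI$, so the sum of the elements is $L$-smooth. The function $h$ is known, closed, convex, and proper, and the main case is $h=0$. We are given $x_0$ and $R$ such that some minimizer has $\|x_0-x_\star\|\le R$, and we write $F_\star=F(x_\star)$.

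In the *black-box setup*, $h=0$ and a query returns $F(x)$ and $\nabla F(x)$. In the *partially separable setup*, a query consists of points $u_1,\dots,u_m\in\mathbb R^d$ and returns all $f_i(u_i)$ and $\nabla f_i(u_i)$. A query of the second kind simulates one of the first kind. We count queries only. The symbols $\tilde{\mathcal O}$, $\tilde\Omega$, $\tilde\Theta$ hide logarithmic factors, including powers of $\log m$.

### 1.2 Prior works

For general smooth convex functions, the fast gradient method (FGM) [19] has rate $\mathcal O(LR^2/K^2)$. This order is optimal [18], and the exact minimax constant is known [8, 14]. For finite sums with high-dimensional components, observing the components separately does not help deterministic methods [23]. None of these lower bounds respects a known sparsity pattern.

Sparse Hessians can be recovered from a few gradient differences [6]. This solves sparse quadratics, but it gives no global information when the Hessian is discontinuous. Griewank and Toint introduced partial separability [11], and studied when a convex function of this kind splits into convex elements [12]. Parallel coordinate methods use the structure to enlarge their stepsizes, while keeping the rate $\mathcal O(1/K^2)$ [10]. Chen, Toint, and Wang [5] show, in the nonconvex setting, that using the structure does not worsen the order of evaluation complexity.

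The closest work is that of Dong, Jiang, Lee, Padmanabhan, and Ye [7]. They minimize a sum of low-dimensional convex elements with $\tilde{\mathcal O}(md)$ evaluations of single elements, chosen one after another. They also note that interior-point methods use $\tilde{\mathcal O}(\sqrt m)$ evaluations of all elements when $d$ is fixed. We count evaluations of all elements, and seek bounds that depend on $m$ only logarithmically. Our lower bound shows that the evaluations of [7] cannot in general be scheduled deterministically in polylogarithmically many passes.

Our method builds on several known tools. It is a level method [15, 16] with a separate model for each element, as in multicut decomposition [2]. Lemma 3 applies the polytope approximation of Dudley [9] and Bronshtein and Ivanov [3] to slices. Lemma 4 uses the idea of Bhaskara et al. [1] that playing the best of a few candidates removes the $\sqrt T$ from regret bounds. It combines this idea with the accept-or-cut step at a centroid used in [7].

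### 1.3 Contribution

This paper has two contributions. The first is a lower bound for unconstrained smooth functions with a known sparse pattern (Theorem 1), valid in both setups. The second is the method PS-Level (Theorem 2), which matches it in the partially separable setup. We are not aware of a published bound of either kind. Together, they determine the optimal deterministic exponent for function values, for strongly convex problems, and for gradient norms.

In the black-box setup, our results are tight up to logarithms for logarithmic sparsity. For constant sparsity, we prove only the lower bound.

## 2 Sparse functions force the rate $\tilde\Omega(1/K^{2d/(d-2)})$

In this section, we state the lower bound. The construction is given in Section 3.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. For every $d\ge3$, $K\ge2$, and $L,R>0$, there are matrices $A_1,\dots,A_m$, a $(d+5)$-sparse pattern, and a number*

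$$
\mu\ge\frac{cL}{K^{2d/(d-2)}\log^8K}
$$

*such that $m,n\le dK^{\mathcal O(1)}$, each $A_i$ has at most $d$ nonzero columns, and the following holds. For every deterministic method making $K$ queries in either setup, there is a $\mu$-strongly convex instance of (P), with $h=0$ and with these matrices and this pattern, on which the output $\hat x$ satisfies*

$$
F(\hat x)-F_\star\ge\frac{\mu R^2}{2},\qquad\|\nabla F(\hat x)\|^2\ge\mu^2R^2.
$$

*Proof outline.* The variables describe a unit flow in a layered graph with $\tilde{\mathcal O}(K)$ layers. Each node is a line in a finite plane, and the unknown elements sit at the points of the plane. These elements penalize flow that leaves a hidden path. In one query, an element reveals information about only one of the lines through its point. An adversary can therefore postpone choosing the end of the path until after the output. The output must then lose half of its flow along the path, and it pays for this loss. ∎

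**Corollary 1.** *In the black-box setup, every deterministic method with $K$ queries has worst-case error $\Omega(LR^2/(K^2\log^8K))$ on $L$-smooth convex functions with a known $(\lceil\log_2K\rceil+7)$-sparse pattern. Thus FGM is optimal for this class up to logarithms.*

*Proof.* Take $d=\lceil\log_2K\rceil+2$. Then $K^{2d/(d-2)}=K^2K^{4/(d-2)}\le16K^2$. ∎

## 3 Geometric structure of the hard function

We first fix the parameters. For a positive integer $k$, let $q=2^k$ and let $P$ be the least power of two with $P\ge64Kk$. Set

$$
M=Pq=2^r,\qquad T=(K+1)r,\qquad D=3k+2,
$$

$$
\theta=P^{-1/(d-2)},\qquad\delta=\frac{\theta^2}{9},\qquad\gamma=\frac\delta8,\qquad\mu=\frac{\gamma^2}{512\,T^2D^2}.
$$

Take the least $k$ for which

$$
q\ge P/\mu.\tag{1}
$$

The right side is bounded by a fixed polynomial in $K$ and $k$, uniformly in $d\ge3$. Hence $k=\mathcal O(\log K)$. Also $P\le q$, so $r\le2k$. Consequently,

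$$
\mu=\Omega\big(K^{-2-4/(d-2)}\log^{-8}K\big)=\Omega\big(K^{-2d/(d-2)}\log^{-8}K\big).\tag{2}
$$

Let $\mathbb F$ be the field with $q$ elements, and fix a set $\mathcal P\subseteq\mathbb F$ of $P$ *slopes*. The observations and lemmas of this section are proved in Section B of the appendix.

### 3.1 Caps of a cone

Choose unit vectors $\omega_p\in\mathbb R^{d-1}$, $p\in\mathcal P$, at mutual distance at least $\theta$. They exist because a maximal $\theta$-separated subset of the sphere projects to a $\theta$-cover of the unit ball of $\mathbb R^{d-2}$, and so has at least $\theta^{-(d-2)}=P$ points. Define

$$
\mathcal K=\{(u_0,u')\in\mathbb R\times\mathbb R^{d-1}:\|u'\|\le u_0\},\qquad s_p=\frac{(1,\omega_p)}{\sqrt2},\qquad a_p=\frac{(\delta-1,\omega_p)}{\sqrt2}.
$$

Then $s_p\in\mathcal K$, $\|s_p\|=1$, $\|a_p\|\le1$, and $\langle a_p,s_p\rangle=\delta/2$. For $I\subseteq\mathcal P$, remove the caps indexed by $I$:

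$$
\mathcal K_I=\{u\in\mathcal K:\langle a_p,u\rangle\le0\text{ for all }p\in I\},\qquad f_I(u)=\tfrac12\operatorname{dist}(u,\mathcal K_I)^2.
$$

Each $f_I$ is convex and $1$-smooth. We say that $u$ *touches* $p$ if the projection of $u$ onto $\mathcal K$ has positive inner product with $a_p$.

**Observation 1.** *A point $u$ touches at most one slope. If it touches none, then $f_I(u)$ and $\nabla f_I(u)$ do not depend on $I$. If it touches $p$, they depend only on whether $p\in I$.*

### 3.2 Lines of a plane

Let $\mathcal L$ be the set of the $M$ lines $\{(z_1,z_2)\in\mathbb F^2:z_2=pz_1+c\}$ with $p\in\mathcal P$ and $c\in\mathbb F$. Write $p(\ell)$ for the slope of $\ell$. Define a linear map $\mathcal A\colon\mathbb R^{\mathcal L}\to(\mathbb R^d)^{\mathbb F^2}$ on basis vectors by

$$
(\mathcal A\mathbf e_\ell)_z=q^{-1/2}\big(\mathbf 1[z\in\ell]-1/q\big)\,s_{p(\ell)}.
$$

Up to a small shift, a line sends each of its points toward the cap of its slope. The map $\mathcal A$ is dense, but the Fourier slice identity factors it into sparse contractions.

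**Observation 2.** *We have $\mathcal A=B_D\cdots B_1$, where every $B_j$ has operator norm at most $1$ and at most two nonzeros per row. Each column of $B_1$ has at most $d$ nonzeros, and each column of the other factors has at most two.*

### 3.3 The hard function

Identify $\mathcal L$ with $\{0,1\}^r$, and fix $\ell_1\in\mathcal L$. For a bit $b$, let $\ell b$ be the string obtained from $\ell$ by deleting its first bit and appending $b$. This is the de Bruijn graph, in which every node has two incoming and two outgoing edges.

The vector $x$ consists of the following variables:

- node variables $\nu_{t,\ell}$, for $1\le t\le T+1$ and $\ell\in\mathcal L$;
- vectors $w^0_{t,b},\dots,w^D_{t,b}$, for $1\le t\le T$ and $b\in\{0,1\}$, with sizes matching the factors $B_j$.

We write $\lambda_{t,b}=w^0_{t,b}\in\mathbb R^{\mathcal L}$. Its entry $\lambda_{t,b,\ell}$ is the flow from $(t,\ell)$ to $(t+1,\ell b)$. Given sets $I(t,b,z)\subseteq\mathcal P$, define

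$$
\begin{aligned}
2F(x)={}&\sum_\ell\big(\nu_{1,\ell}-\mathbf 1[\ell=\ell_1]\big)^2+\sum_{t,\ell}\big(\nu_{t,\ell}-\lambda_{t,0,\ell}-\lambda_{t,1,\ell}\big)^2\\
&+\sum_{t,\ell}\Big(\nu_{t+1,\ell}-\sum_{\ell'b=\ell}\lambda_{t,b,\ell'}\Big)^2+\sum_{t,b,\ell}\min\{\lambda_{t,b,\ell},0\}^2\\
&+\sum_{t,b}\sum_{j=1}^D\big\|w^j_{t,b}-B_jw^{j-1}_{t,b}\big\|^2+\sum_{t,b,z}2f_{I(t,b,z)}\big(w^D_{t,b,z}\big)+\mu\|x\|^2,
\end{aligned}\tag{3}
$$

where $t$ runs from $1$ to $T$. Only the sets $I(t,b,z)$ are hidden.

This is an instance of (P) with $h=0$. The unknown elements have $d$ variables. All other elements are functions of one linear form in at most three variables, and we pad their matrices with zero rows. The inequalities $(a+b+c)^2\le3(a^2+b^2+c^2)$ and $\|w-B_jw'\|^2\le2\|w\|^2+2\|w'\|^2$ show that $L=10$ is admissible.

A flow variable shares an element with at most $d+4$ other variables. Every other variable does so with at most $\max\{6,d+1\}$ others. Hence $F$ is $(d+5)$-sparse, with a pattern independent of the hidden sets.

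A *path* is a sequence with $\ell_{t+1}=\ell_tb_t$ for $1\le t\le T$. We say that $F$ *hides* the path if there are sets $Z_t\subseteq\ell_t$ with $|Z_t|\ge q/2$ such that $I(t,1-b_t,z)=\{p(\ell_t)\}$ for $z\in Z_t$, and all other sets $I(t,b,z)$ are empty.

**Lemma 1.** *The $K$ queries of any deterministic method can be answered so that, for at least $M/2$ lines $\ell$, the answers agree with a function hiding a path with $\ell_{T+1}=\ell$.*

**Lemma 2.** *Suppose $F$ hides a path. Then $F_\star\le2\mu TD$, and every $x$ with $\nu_{T+1,\ell_{T+1}}\le1/2$ satisfies $F(x)\ge4\mu TD$.*

*Proof of Theorem 1.* Let $x_0=0$, answer as in Lemma 1, and let $\hat x$ be the output. If one of the available endpoints has $\hat\nu_{T+1,\ell}\le1/2$, choose it. Lemma 2 then gives $F(\hat x)\ge4\mu TD$. Otherwise $\|\hat x\|^2\ge M/8$, and by (1) any choice gives

$$
F(\hat x)\ge\mu M/16\ge P^2/16\ge1\ge4\mu TD.
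$$

Since $\frac\mu2\|x_\star\|^2\le F_\star\le2\mu TD$, we may take $R^2=4TD$. Thus $F(\hat x)-F_\star\ge2\mu TD=\mu R^2/2$. Strong convexity gives $\|\nabla F(\hat x)\|^2\ge2\mu(F(\hat x)-F_\star)\ge\mu^2R^2$. Rescaling $x$ and $F$ gives arbitrary $L$ and $R$ and preserves $\mu/L$, so (2) completes the proof. ∎

## 4 A matching rate in the partially separable setup

In this section, we present a method that attains the bound of Theorem 1. The symbols of Section 3 are no longer in use, and constants may depend on $d$.

By translating and rescaling, assume $x_0=0$ and $L=R=1$. Let $X=\{x\in\operatorname{dom}h:\|x\|\le1\}$. For a target accuracy $\varepsilon\in(0,1/2]$, set

$$
\alpha=\varepsilon^{1/d},\qquad\Lambda=(d+1)\ln\frac{10^4m}{\varepsilon^2},\qquad\omega=\frac1{1+100(d+1)},\qquad\Gamma=\frac{1200\Lambda}{\omega}.
$$

Let $T=2^J$, with $J\ge0$, be the least power of two satisfying

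$$
T\ge2\Gamma(J+2)\,\alpha/\sqrt\varepsilon.\tag{4}
$$

In particular, $T\ge4\Gamma$.

The method runs in phases. A phase starts with a point $y\in X$ and affine functions $\ell_i$ satisfying $\ell_i\le f_i$ on $2\mathbb B$. These certify the gap

$$
\Delta=F(y)-\inf_{x\in X}\Big[\sum_i\ell_i(A_ix)+h(x)\Big]\ \ge\ F(y)-F_\star.
$$

Initially, $\ell_i$ is the tangent of $f_i$ at $0$ and $y$ attains the infimum, so $\Delta\le1/2$. Define

$$
\phi_i(v)=f_i(A_iy+v)-f_i(A_iy)-\langle\nabla\ell_i,v\rangle,\qquad\sigma_i=f_i(A_iy)-\ell_i(A_iy)\ge0,
$$

$$
H(x)=h(x)-h(y)+\sum_i\langle\nabla\ell_i,A_i(x-y)\rangle.
$$

Since $H(y)=0$, we have

$$
F(x)-F(y)=\sum_i\phi_i(A_i(x-y))+H(x),\qquad\Delta=\sum_i\sigma_i-\inf_XH\ \ge\ \sum_i\sigma_i.\tag{5}
$$

### 4.1 Modeling one element

Fix an element and drop its index. On $V=2\mathbb B-Ay$ we have $\phi\ge-\sigma$, and $\mathbb B\subseteq V\subseteq3\mathbb B$. Define

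$$
\psi(g)=\max_{v\in V}\{\langle g,v\rangle-\phi(v)\},\qquad\mathcal G_E=\{g:\psi(g)\le E\}.
$$

A *level* is a number $E=2^{-j}$ with $\max\{\sigma,\varepsilon/m\}\le E\le1$.

A *probe* of a slope $g$ at level $E$ finds $v\in V$ with

$$
\hat\psi:=\langle g,v\rangle-\phi(v)\ge\psi(g)-E/100.
$$

It yields the two inequalities

$$
\phi\ge\langle g,\cdot\rangle-\hat\psi-E/100\ \text{ on }V,\qquad\psi\ge\hat\psi+\langle\,\cdot-g,v\rangle\ \text{ on }\mathbb R^d.\tag{6}
$$

We call the first a *cut*. The *model* $\check\phi$ is the maximum of $-\sigma$ and all cuts found so far in the phase, at all levels.

The first lemma describes the probes made at the start of a phase. Allowing dilation by a factor $2$ saves one dimension, and this produces the exponent $d-2$.

**Lemma 3.** *For each level $E$, one can find with $\mathcal O(\alpha^{-(d-2)/2}\log^2(m/\varepsilon))$ probes a finite set $S_E\subseteq7\sqrt E\,\mathbb B$ such that*

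$$
\check\phi\ge\langle s,\cdot\rangle-2E\ \text{ for all }s\in S_E,\qquad\mathcal G_E\subseteq2\operatorname{conv}S_E+\alpha\sqrt E\,\mathbb B.
$$

The element then receives trial points $v_1,\dots,v_T\in2\mathbb B$, one at a time. For each level, it keeps a convex set of pairs $(g,b)$, starting from

$$
O_1=\big(2\operatorname{conv}S_E+2\alpha\sqrt E\,\mathbb B\big)\times[0,2E].
$$

Before $v_t$ arrives, it performs the following *test*, with $\eta=100\Lambda/(TE)$.

1. Compute the mean $c$ and covariance $\Sigma$ of the density on $O_t$ proportional to $\exp\big(\eta\sum_{\tau<t}(\langle g,v_\tau\rangle-b)\big)$.
2. For each of the $2(d+1)$ points $(g,b)=c\pm\frac1{10}\Sigma^{1/2}\mathbf e_j$, probe $g$.
3. If some probe has $\hat\psi>b$, choose one such probe and set $O_{t+1}=\{(g',b')\in O_t:b'\ge\hat\psi+\langle g'-g,v\rangle\}$. Otherwise set $O_{t+1}=O_t$.

Let $\check\phi_t$ be the model after these tests, and put $a_t=\check\phi_t(v_t)$. Write $\bar v$ and $\bar a$ for averages over $t$, and let $\rho=\max_t\|v_t\|$.

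**Lemma 4.** *If a level $E$ satisfies $E\ge\Gamma(\bar a+\sigma)$ and $E\ge(2\Gamma\alpha\rho/T)^2$, then*

$$
\langle g,\bar v\rangle-\psi(g)\le\bar a+0.03E\qquad\text{for all }g\in\mathcal G_E.
$$

Section C of the appendix proves both lemmas, and shows that a probe costs $\mathcal O(\log(m/\varepsilon))$ evaluations of the element.

### 4.2 The $\tilde{\mathcal O}(1/K^{2d/(d-2)})$ rate with PS-Level

The method (**PS-Level**) repeats the following phase while $\Delta>\varepsilon$, and then returns $y$.

1. Apply Lemma 3 to every element and level.
2. For $t=1,\dots,T$, perform the test for every element and level, and form
$$
C_t=\Big\{x\in X:\sum_i\check\phi_{i,t}(A_i(x-y))+H(x)\le-(1-1/\Gamma)\Delta\Big\}.
$$
   - If $C_t$ is empty, replace the $\ell_i$ by minorants with gap at most $(1-1/\Gamma)\Delta$, and end the phase.
   - Otherwise, let $z_t$ be the point of least norm in $C_t$, and give element $i$ the trial point $v_{i,t}=A_i(z_t-y)$.
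3. Replace $y$ by $y^+=(y+\bar z)/2$, where $\bar z=\frac1T\sum_tz_t$, and keep the $\ell_i$.

The new minorants in step 2 exist by the minimax theorem (Fact 3). It replaces each $\check\phi_{i,t}$ by one convex combination of its affine pieces without changing the infimum over $X$. Undoing the shift in the definition of $\phi_i$ turns this combination into a minorant of $f_i$ on $2\mathbb B$.

**Theorem 2.** *Consider (P) in the partially separable setup, with $d\ge3$ fixed. For $\varepsilon\in(0,1/2]$, PS-Level returns $y$ with $F(y)-F_\star\le\varepsilon LR^2$ after*

$$
\mathcal O\big(\varepsilon^{-(1/2-1/d)}\log^6(m/\varepsilon)\big)
$$

*queries.*

*Proof.* We show that a phase reaching step 3 decreases $F$ by at least $\Delta/4$.

First, we bound the trial points. Put $z_0=0$. The sets $C_t$ are closed, convex, and decreasing, so

$$
\|z_t-z_\tau\|^2\le\|z_t\|^2-\|z_\tau\|^2\qquad\text{for }0\le\tau<t.
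$$

Thus the squared increments of $z$ over the dyadic intervals of any one length sum to at most $1$. Each $z_t-y$ is the sum of $-y$ and at most one such increment for each of the $J+1$ lengths. By Cauchy–Schwarz,

$$
\rho_i^2\le(J+2)\Big(\|A_iy\|^2+\sum_{[\tau,t]\text{ dyadic}}\|A_i(z_t-z_\tau)\|^2\Big).
$$

Summing over $i$ gives $\sum_i\rho_i^2\le(J+2)^2$. By (4),

$$
\sum_i(2\Gamma\alpha\rho_i/T)^2\le\varepsilon.\tag{7}
$$

Next, $z_t\in C_t$ and (5) give $\sum_i(a_{i,t}+\sigma_i)\le\Delta/\Gamma$, with nonnegative summands. Hence

$$
\sum_i\Gamma(\bar a_i+\sigma_i)\le\Delta.\tag{8}
$$

Now let $g_i=\nabla\phi_i(\bar v_i/2)$. By convexity and smoothness,

$$
\psi_i(g_i)=\langle g_i,\bar v_i/2\rangle-\phi_i(\bar v_i/2)\in[0,1/2].
$$

By (5), (7), and (8), each of the five numbers

$$
\psi_i(g_i),\qquad\sigma_i,\qquad\Gamma(\bar a_i+\sigma_i),\qquad(2\Gamma\alpha\rho_i/T)^2,\qquad\varepsilon/m
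$$

lies in $[0,1/2]$. Let $E_i$ be the least level that is at least their maximum. It is at most twice their sum. Lemma 4 yields

$$
\begin{aligned}
2\phi_i(\bar v_i/2)&=\langle g_i,\bar v_i\rangle-2\psi_i(g_i)\le\bar a_i+0.03E_i-\psi_i(g_i)\\
&\le\bar a_i+0.06\big[\sigma_i+\Gamma(\bar a_i+\sigma_i)+(2\Gamma\alpha\rho_i/T)^2+\varepsilon/m\big].
\end{aligned}
$$

Sum over $i$, and use $2H(y^+)\le\frac1T\sum_tH(z_t)$, the definition of $C_t$, and $\varepsilon<\Delta$. We obtain

$$
2\big(F(y^+)-F(y)\big)\le-(1-1/\Gamma)\Delta+0.24\Delta\le-\Delta/2.
$$

Every phase therefore multiplies $\Delta$ by at most $1-1/\Gamma$.

It remains to count queries. Write $Q=\log(m/\varepsilon)$. There are $\mathcal O(Q^2)$ phases and $\mathcal O(Q)$ levels. Since $T=\mathcal O(Q^2\varepsilon^{1/d-1/2})$ and $\alpha^{-(d-2)/2}=\varepsilon^{1/d-1/2}$, each level uses $\mathcal O(Q^2\varepsilon^{1/d-1/2})$ probes per phase. Each probe uses $\mathcal O(Q)$ evaluations. One query serves one evaluation of every element, which proves the bound. ∎

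### 4.3 Strong convexity and small gradients

**Corollary 2.** *Consider (P) in the partially separable setup, with $d\ge3$ fixed.*

*(a) If $F$ is $\mu$-strongly convex and $\kappa=L/\mu\ge1$, then $\tilde{\mathcal O}(j\kappa^{1/2-1/d})$ queries give $\|y-x_\star\|\le2^{-j}R$.*

*(b) If $h=0$ and $\beta\in(0,1/2]$, then $\tilde{\mathcal O}(\beta^{-(1/2-1/d)})$ queries give $\|\nabla F(y)\|\le2\beta LR$. Thus the squared gradient norm has rate $\tilde{\mathcal O}(L^2R^2/K^{4d/(d-2)})$.*

*No deterministic method improves either exponent.*

*Proof.* For (a), Theorem 2 with $\varepsilon=1/(8\kappa)$ halves the bound on the distance. Restart $j$ times.

For (b), use Nesterov's regularization [21] and set $h(x)=\frac{\beta L}{2}\|x-x_0\|^2$. The regularized minimizer $x_\beta$ satisfies $\|x_\beta-x_0\|\le R$, so the original function has $\|\nabla F(x_\beta)\|\le\beta LR$. By (a), we can find $y$ with $\|y-x_\beta\|\le\beta R$, and smoothness gives the claim.

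Optimality in (b) is the gradient bound of Theorem 1. For (a), note that when $h=0$, the inequality $\|y-x_\star\|<R/\sqrt\kappa$ implies $F(y)-F_\star<\mu R^2/2$. So Theorem 1 applies with $j=\mathcal O(\log\kappa)$. ∎

## 5 Conclusion

We showed that a known sparsity pattern with $s$ nonzeros per row improves the exponent of smooth convex minimization by at most $\mathcal O(1/s)$. For convex elements of size $d$ that are observed separately, the optimal exponent is exactly $2d/(d-2)$. Both bounds come from the same count: a cone in $\mathbb R^d$ has about $\alpha^{-(d-2)/2}$ disjoint caps of depth $\alpha$.

Three questions remain. We do not know whether constant sparsity improves on $1/K^2$ in the black-box setup, where convex elements are not observed and need not exist. Our lower bound does not cover randomized methods. Finally, PS-Level integrates log-concave densities and solves a convex program at every step, and it would be useful to attain its rate with cheap iterations.

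## References

[1] A. Bhaskara, S. Gollapudi, S. Im, K. Kollias, and K. Munagala. Online learning and bandits with queried hints. *ITCS*, 2023. arXiv:2211.02703.

[2] J. R. Birge and F. V. Louveaux. A multicut algorithm for two-stage stochastic linear programs. *European Journal of Operational Research*, 1988.

[3] E. M. Bronshtein and L. D. Ivanov. The approximation of convex sets by polyhedra. *Siberian Mathematical Journal*, 1975.

[4] S. Bubeck. Convex optimization: Algorithms and complexity. *Foundations and Trends in Machine Learning*, 2015.

[5] X. Chen, Ph. L. Toint, and H. Wang. Partially separable convexly-constrained optimization with non-Lipschitzian singularities and its complexity. arXiv:1704.06919, 2017.

[6] A. R. Curtis, M. J. D. Powell, and J. K. Reid. On the estimation of sparse Jacobian matrices. *Journal of the Institute of Mathematics and Its Applications*, 1974.

[7] S. Dong, H. Jiang, Y. T.Lee, S. Padmanabhan, and G. Ye. Decomposable non-smooth convex optimization with nearly-linear gradient oracle complexity. *NeurIPS*, 2022. arXiv:2208.03811.

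[8] Y. Drori. The exact information-based complexity of smooth convex minimization. *Journal of Complexity*, 2017.

[9] R. M. Dudley. Metric entropy of some classes of sets with differentiable boundaries. *Journal of Approximation Theory*, 1974.

[10] O. Fercoq and P. Richtárik. Accelerated, parallel, and proximal coordinate descent. *SIAM Journal on Optimization*, 2015.

[11] A. Griewank and Ph. L. Toint. On the unconstrained optimization of partially separable functions. In *Nonlinear Optimization 1981*. Academic Press, 1982.

[12] A. Griewank and Ph. L. Toint. On the existence of convex decompositions of partially separable functions. *Mathematical Programming*, 1984.

[13] B. Grünbaum. Partitions of mass-distributions and of convex bodies by hyperplanes. *Pacific Journal of Mathematics*, 1960.

[14] D. Kim and J. A. Fessler. Optimized first-order methods for smooth convex minimization. *Mathematical Programming*, 2016.

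[15] G. Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. *Mathematical Programming*, 2015.

[16] C. Lemaréchal, A. Nemirovskii, and Y. Nesterov. New variants of bundle methods. *Mathematical Programming*, 1995.

[17] L. Lovász and S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Structures & Algorithms*, 2007.

[18] A. S. Nemirovsky and D. B. Yudin. *Problem Complexity and Method Efficiency in Optimization*. Wiley, 1983.

[19] Y. Nesterov. A method of solving a convex programming problem with convergence rate $O(1/k^2)$. *Soviet Mathematics Doklady*, 1983.

[20] Y. Nesterov. *Lectures on Convex Optimization*. Springer, 2018.

[21] Y. Nesterov. How to make the gradients small. *Optima*, 2012.

[22] M. Sion. On general minimax theorems. *Pacific Journal of Mathematics*, 1958.

[23] B. Woodworth and N. Srebro. Tight complexity bounds for optimizing composite objectives. *NeurIPS*, 2016.

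## A Preliminary facts

**Fact 1** ([13, 17]; see also [7, §2.3]). *Let a log-concave probability density have mean $c$ and covariance $\Sigma\succ0$. Every halfspace containing a point $k$ with $\|\Sigma^{-1/2}(k-c)\|\le t$ has probability at least $1/\mathrm e-t$.*

**Fact 2** ([4, Theorem 2.1]). *Suppose a convex function varies by at most $B$ on a convex body in $\mathbb R^d$. After $j$ value-and-gradient evaluations, the center of gravity method finds a point whose value exceeds the minimum by at most $B(1-1/\mathrm e)^{j/d}$.*

**Fact 3** ([22]). *Let $X$ be convex and $W$ compact and convex. If a real function $\Phi(x,w)$ is convex and lower semicontinuous in $x$, and affine and continuous in $w$, then $\inf_X\max_W\Phi=\max_W\inf_X\Phi$.*

## B Omitted proofs of Section 3

*Proof of Observation 1.* A nonzero $u\in\mathcal K$ with $\langle a_p,u\rangle\ge0$ satisfies

$$
\|u'/u_0-\omega_p\|^2\le2-2(1-\delta)=2\delta.
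$$

Since $2\sqrt{2\delta}<\theta$, the closed caps $\{u\in\mathcal K:\langle a_p,u\rangle\ge0\}$ meet only at the origin. Hence a point touches at most one slope.

If $u$ touches no slope in $I$, its projection onto $\mathcal K$ lies in $\mathcal K_I$, and so is also its projection onto $\mathcal K_I$.

Suppose $u$ touches $p\in I$, and let $\pi$ be its projection onto $\mathcal K_{\{p\}}$. Then $\langle a_p,\pi\rangle=0$. Otherwise $\pi$ would be a local, and hence global, nearest point of $\mathcal K$, which is impossible because $u$ touches $p$. So $\pi$ lies in the closed cap of $p$ and satisfies all the other constraints. It is therefore the projection onto $\mathcal K_I$.

In both cases, the projection determines $f_I(u)$ and $\nabla f_I(u)$. ∎

*Proof of Observation 2.* Let $B_1$ map $\lambda$ to $(\lambda_\ell s_{p(\ell)})_\ell$. This is an isometry, with at most one nonzero per row and $d$ per column. The remaining factors act identically on each of the $d$ coordinates.

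Identify $\mathbb F$ with $\mathbb F_2^k$, and let $p^\top$ be the transpose of multiplication by $p$. Index lines by $(p,c)$, and apply three maps.

1. For each $p$, apply the orthogonal Walsh–Hadamard transform in $c$. This is a product of $k$ orthogonal matrices with two nonzeros per row and column. It sends $\mathbf e_{(p,c)}$ to $q^{-1/2}\sum_\xi(-1)^{\xi\cdot c}\mathbf e_{(p,\xi)}$.
2. Send $\mathbf e_{(p,0)}$ to $0$. For $\xi\ne0$, send $\mathbf e_{(p,\xi)}$ to $\mathbf e_{(p^\top\xi,\xi)}\in\mathbb R^{\mathbb F^2}$. These images are distinct because $(p-p')^\top$ is invertible for $p\ne p'$. So this map is a contraction with at most one nonzero per row and column.
3. Apply the orthogonal Walsh–Hadamard transform on $\mathbb F^2$, which has $2k$ factors of the kind in step 1.

The value of the result at $(z_1,z_2)$ is

$$
q^{-3/2}\sum_{\xi\ne0}(-1)^{\xi\cdot(c+pz_1+z_2)}=q^{-1/2}\big(\mathbf 1[z_2=pz_1+c]-1/q\big).
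$$

The number of factors is $1+k+1+2k=D$. ∎

*Proof of Lemma 1.* It suffices to treat the partially separable setup. A query *marks* $(t,z,p)$ if, for some $b$, the point it submits to the element $(t,b,z)$ touches $p$. A line $\ell$ is *exposed* at stage $t$ if $(t,z,p(\ell))$ has been marked for more than $q/2$ points $z\in\ell$.

By Observation 1, a query marks at most $2q^2$ triples per stage. A point and a slope determine one line. Hence, at all times, the fraction of exposed lines at any stage is at most

$$
\frac{2Kq^2}{(q/2)M}=\frac{4K}{P}\le\frac1{8r}.
$$

Divide the stages into $K+1$ consecutive blocks of length $r$. A route through a block consists of a starting line and $r$ bits. Its endpoint, which starts the next block, is the string of these bits. Call a route *clear* if none of its lines at the $r$ stages of the block is exposed. Call a starting line *good* if at least half of its $M$ routes are clear.

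In a uniformly random route, the line at each stage is uniform. So the route fails to be clear with probability at most $1/8$. By Markov's inequality, at least $3M/4$ starting lines are good.

We maintain the following invariant. Before query $j$, the path is fixed in blocks $1,\dots,j-1$, and its current line is good for block $j$ with respect to the first $j-1$ queries. This holds for $j=1$, when nothing is marked and all sets $I(t,b,z)$ are empty.

On receiving query $j$, consider the routes through block $j$ from the current line that were clear before this query. They have at least $M/2$ distinct endpoints. At most $M/4$ lines fail to be good for block $j+1$ with respect to the first $j$ queries. Choose one of these routes with a good endpoint.

At each stage $t$ of the block, let $Z_t$ consist of the points $z\in\ell_t$ for which the first $j-1$ queries did not mark $(t,z,p(\ell_t))$. Then $|Z_t|\ge q/2$. Set $I(t,1-b_t,z)=\{p(\ell_t)\}$ for $z\in Z_t$. By Observation 1, this changes no earlier answer. Now answer query $j$ using the current sets. The invariant is preserved.

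After query $K$, at least $M/2$ routes through the last block are clear, and their endpoints are distinct. Any one of them can be installed in the same way without changing an answer. ∎

*Proof of Lemma 2.* **Upper bound on $F_\star$.** Send one unit of flow along the hidden path, and set $w^j_{t,b}=B_jw^{j-1}_{t,b}$. Call this point $x^\circ$. Since the factors are contractions,

$$
\|x^\circ\|^2\le T+1+T(D+1)\le2TD.
$$

The first five sums in (3) vanish at $x^\circ$. We have $w^D_{t,1-b_t}=0$, which lies in every cone. The sets $I(t,b_t,z)$ are empty, and $w^D_{t,b_t}=\mathcal A\mathbf e_{\ell_t}$. Its blocks on $\ell_t$ lie in $\mathcal K$, and each of its other blocks has norm $q^{-3/2}$. By (1),

$$
F(x^\circ)\le\frac{T}{2q}+\mu TD\le2\mu TD.
$$

**Lower bound on $F(x)$.** Let $\Phi=2F(x)$, and let $\beta_t=\lambda_{t,1-b_t,\ell_t}$ be the flow leaving the path at stage $t$. To compare $\nu_{t+1,\ell_{t+1}}$ with $\nu_{t,\ell_t}-\beta_t$, use the outflow residual at $(t,\ell_t)$, the inflow residual at $(t+1,\ell_{t+1})$, and the negative part of the other incoming flow. Together with the source residual, these are $3T+1$ quantities whose squares are distinct terms of (3). By Cauchy–Schwarz,

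$$
\nu_{T+1,\ell_{T+1}}\ge1-\sum_t\beta_t-2\sqrt{T\Phi}.\tag{9}
$$

Fix $t$, and write $b=1-b_t$ and $p=p(\ell_t)$. Define $G\in(\mathbb R^d)^{\mathbb F^2}$ by $G_z=q^{-1/2}a_p$ for $z\in Z_t$, and $G_z=0$ otherwise. Then $\|G\|\le1$. Put

$$
r_{t,0}=\Big(\sum_z2f_{I(t,b,z)}(w^D_{t,b,z})\Big)^{1/2},\qquad r_{t,j}=\|w^j_{t,b}-B_jw^{j-1}_{t,b}\|\quad(1\le j\le D).
$$

Since $\langle a_p,\cdot\rangle\le0$ on $\mathcal K_{\{p\}}$, we have $\langle G,w^D_{t,b}\rangle\le r_{t,0}$. Since the factors are contractions, $\|w^D_{t,b}-\mathcal A\lambda_{t,b}\|\le\sum_{j\ge1}r_{t,j}$. Hence

$$
\langle G,\mathcal A\lambda_{t,b}\rangle\le\sum_{j=0}^Dr_{t,j}.
$$

On the other hand,

$$
\langle G,\mathcal A\mathbf e_\ell\rangle=\frac1q\Big(|Z_t\cap\ell|-\frac{|Z_t|}{q}\Big)\langle a_p,s_{p(\ell)}\rangle.
$$

For $\ell=\ell_t$, this is at least $\frac12\cdot\frac12\cdot\frac\delta2=\gamma$. For $\ell\ne\ell_t$, the two lines share at most one point, so its absolute value is at most $1/q$. By (1), the coefficients for $\ell\ne\ell_t$ form a vector of norm at most $\sqrt M/q\le\sqrt\mu$. Therefore

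$$
\gamma\beta_t\le\sum_{j=0}^Dr_{t,j}+\sqrt\mu\,\|\lambda_{t,b}\|,
$$

where the inequality is trivial if $\beta_t\le0$.

Over all $t$, the squares of the $T(D+2)$ terms on the right sum to at most $\Phi$. Thus $\sum_t\beta_t\le\sqrt{T(D+2)\Phi}/\gamma$. If $\nu_{T+1,\ell_{T+1}}\le1/2$, then (9) gives

$$
\frac12\le\sqrt{T\Phi}\Big(2+\frac{\sqrt{D+2}}{\gamma}\Big)\le\frac{4\sqrt{TD\Phi}}{\gamma}.
$$

Hence $F(x)\ge\gamma^2/(128TD)=4\mu TD$. ∎

## C Omitted proofs of Section 4

### C.1 Slopes and probes

The function $\psi$ is convex, nonnegative, and $3$-Lipschitz, and $\psi(0)\le\sigma$. So $0\in\mathcal G_E$ for every level $E$.

Let $g\in\mathcal G_E$, and take $v\in\mathbb B\subseteq V$ of length $\sqrt E$ in the direction of $g-\nabla\phi(0)$. Smoothness gives

$$
E\ge\langle g,v\rangle-\phi(v)\ge\sqrt E\,\|g-\nabla\phi(0)\|-E/2.
$$

Thus $\|g-\nabla\phi(0)\|\le\frac32\sqrt E$. Applying this also to $g=0$, we obtain

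$$
\|\nabla\phi(0)\|\le3/2,\qquad\mathcal G_E\subseteq3\sqrt E\,\mathbb B.\tag{10}
$$

Every slope that we probe has norm $\mathcal O(1)$. For Lemma 3 this is clear from the construction below, and for the tests it follows from $O_1\subseteq16\sqrt E\,\mathbb B\times[0,2E]$. So $\phi-\langle g,\cdot\rangle$ varies by $\mathcal O(1)$ on $V$. By Fact 2, a probe takes $\mathcal O(\log(m/\varepsilon))$ evaluations.

### C.2 Proof of Lemma 3

Put $r=3\sqrt E$ and $\zeta=\alpha E/6$. Start with $S_E=\{0\}$, which is allowed since $\check\phi\ge-\sigma\ge-2E$.

Consider each hyperplane $\Pi=\{g:g_j=\tau\}$ with $1\le j\le d$ and $\tau=\pm2^{-i}r$, where $i\ge0$ and $|\tau|\ge\alpha\sqrt E/(2\sqrt d)$. There are $\mathcal O(\log(m/\varepsilon))$ such hyperplanes. Let $U$ be the ball in $\Pi$ of radius $2r$ about $\tau\mathbf e_j$. On its boundary, a sphere of dimension $d-2$, choose a net of mesh $\sqrt\alpha\,r/3$ with $\mathcal O(\alpha^{-(d-2)/2})$ points.

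**Approximate projections.** For each net point $p$, start from the region $U$ and repeatedly probe the centroid $c$ of the current region.

- If $\hat\psi>3E/2$, discard the points with $\langle g-c,v\rangle\ge0$. By (6), they all have $\psi(g)>3E/2$.
- Otherwise, add $c$ to $S_E$, and discard the points with $\langle g-c,c-p\rangle\ge0$. They all satisfy $\|g-p\|\ge\|c-p\|$. The cut at $c$ gives $\check\phi\ge\langle c,\cdot\rangle-2E$.

Stop once the volume is smaller than that of a ball of radius $\zeta$ in $\Pi$. By Fact 1, this takes $\mathcal O(\log(m/\varepsilon))$ probes. All added points have norm at most $\sqrt5\,r\le7\sqrt E$.

Let $g\in\mathcal G_E\cap\Pi$. By (10), the ball of radius $\zeta$ about $g$ in $\Pi$ lies in $U$. On this ball, $\psi\le E+3\zeta\le3E/2$. Some point of the ball was discarded, necessarily by the second rule. Hence some $s\in S_E\cap\Pi$ satisfies

$$
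\|s-p\|\le\|g-p\|+\zeta.\tag{11}
$$

**Approximating a slice.** Let $w$ be a unit vector parallel to $\Pi$. The ray from $g$ in direction $w$ meets the boundary of $U$ at distance at least $r$. Let $p$ be a net point within $\sqrt\alpha\,r/3$ of the meeting point. Then $\langle w,p-g\rangle\ge r/2$, and the component of $p-g$ orthogonal to $w$ has norm at most $\sqrt\alpha\,r/3$. Therefore

$$
\|p-g\|-\langle w,p-g\rangle\le\frac{\alpha r^2/9}{r}=\frac{\alpha\sqrt E}{3}.
$$

With $s$ from (11), we get

$$
\langle w,s-g\rangle\ge\langle w,p-g\rangle-\|s-p\|\ge-\alpha\sqrt E/3-\zeta\ge-\alpha\sqrt E/2.
$$

Since $w$ was arbitrary, $g$ lies within $\alpha\sqrt E/2$ of $\operatorname{conv}(S_E\cap\Pi)$.

**From slices to the body.** Let $g\in\mathcal G_E$. If $\|g\|\le\alpha\sqrt E$, the required inclusion holds because $0\in S_E$. Otherwise some coordinate has $|g_j|>\alpha\sqrt E/\sqrt d$. Then $g/\lambda$ lies on one of our hyperplanes for some $\lambda\in[1,2]$. It also lies in $\mathcal G_E$, which is convex and contains $0$. Thus

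$$
g\in\lambda\operatorname{conv}S_E+(\lambda\alpha\sqrt E/2)\,\mathbb B\subseteq2\operatorname{conv}S_E+\alpha\sqrt E\,\mathbb B.\qquad∎
$$

### C.3 Proof of Lemma 4

Define the affine functions and the potential

$$
Y_t(g,b)=\langle g,v_t\rangle-b-a_t-E/100,\qquad W_t=\int_{O_t}\exp\Big(\eta\sum_{\tau<t}Y_\tau\Big).
$$

The integrand, once normalized, is the density used in test $t$.

**A set that is never removed.** Fix $g^\circ\in\mathcal G_E$, let $\zeta=\alpha E/600$, and put

$$
U=(g^\circ+\zeta\mathbb B)\times[\psi(g^\circ)+3\zeta,\ \psi(g^\circ)+4\zeta].
$$

By Lemma 3, $U\subseteq O_1$. Every $(g,b)\in U$ has $b\ge\psi(g)$, so by (6) no test removes it. Taking $g^\circ=0$ shows that every $O_t$ has nonempty interior, at every level. The tests are therefore well defined. Moreover,

$$
\ln\frac{\operatorname{vol}O_1}{\operatorname{vol}U}\le(d+1)\ln\frac{10^4}{\alpha E}\le\Lambda.\tag{12}
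$$

**A one-sided bound.** By Lemma 3, $\langle s,v_t\rangle\le a_t+2E$ for all $s\in S_E$. Hence, on $O_1$,

$$
Y_t\le a_t+4E+2\alpha\sqrt E\,\rho.
$$

Since $a_\tau+\sigma\ge0$ for every $\tau$, we have $a_t\le T(\bar a+\sigma)$. The assumptions of the lemma and $T\ge4\Gamma$ bound each of the three terms by $TE/\Gamma$. Thus

$$
\eta Y_t\le300\Lambda/\Gamma=\omega/4\qquad\text{on }O_1.\tag{13}
$$

**The potential is nonincreasing.** Expectations below refer to the density of test $t$.

Suppose some probe has $\hat\psi>b$. The removed halfspace contains the tested point, so by Fact 1 it has probability at least $1/\mathrm e-1/10>1/4$. By (13),

$$
W_{t+1}/W_t\le\tfrac34\,\mathrm e^{\omega/4}\le1.
$$

Suppose instead that all probes have $\hat\psi\le b$. Their cuts belong to $\check\phi_t$, so $Y_t\le0$ at all tested points. Put $u=-\eta\,\mathbb EY_t=-\eta Y_t(c)$. Then

$$
u\ge\frac\eta{10}\,\|\Sigma^{1/2}\nabla Y_t\|_\infty,\qquad\text{and so}\qquad\operatorname{Var}(\eta Y_t)\le100(d+1)u^2.
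$$

If $u\le\omega$, use (13) and the inequality $\mathrm e^z\le1+z+z^2$ for $z\le1$:

$$
W_{t+1}/W_t=\mathbb E\,\mathrm e^{\eta Y_t}\le1-u+u^2/\omega\le1.
$$

If $u>\omega$, then by Fact 1 we have $\eta Y_t\le-u$ with probability at least $1/\mathrm e$. Since $\omega<1/100$,

$$
W_{t+1}/W_t\le(1-1/\mathrm e)\,\mathrm e^{\omega/4}+\mathrm e^{-1-\omega}\le1+0.17\omega-0.36\omega\le1.
$$

**Conclusion.** We have shown that $W_{T+1}\le W_1=\operatorname{vol}O_1$. Since $U\subseteq O_{T+1}$, inequality (12) gives

$$
\min_U\frac1T\sum_tY_t\le\frac{\Lambda}{\eta T}=\frac E{100}.
$$

On $U$, the bound $\|\bar v\|\le2$ gives

$$
\frac1T\sum_tY_t\ge\langle g^\circ,\bar v\rangle-\psi(g^\circ)-\bar a-E/100-6\zeta.
$$

As $6\zeta\le E/100$, we conclude that $\langle g^\circ,\bar v\rangle-\psi(g^\circ)\le\bar a+0.03E$. ∎
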